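# Curvature estimates and compactness for H-surfaces of bounded genus in three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an intrinsic curvature estimate for surfaces of bounded genus and non-zero constant mean curvature embedded in an arbitrary Riemannian three-manifold. Away from the boundary, curvature concentrates only in a bounded number of catenoidal necks. No bound on area or Morse index is assumed, and the surfaces need not separate. We deduce an analogue of the Choi–Schoen compactness theorem, a one-sided curvature estimate that does not require simple connectivity, and a lamination closure theorem. The proofs are independent of Colding–Minicozzi theory.

## 1. Introduction.

This paper describes how the curvature of embedded surfaces of non-zero constant mean curvature and bounded genus can blow up in a Riemannian three-manifold. There is only one way: two sheets that curve away from each other come into contact and are joined by small catenoids.

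Throughout, $N$ is an oriented Riemannian three-manifold. An *$H$-surface* is a smooth surface $M$, possibly disconnected and possibly with boundary, that is injectively immersed in $N$ with constant mean curvature $H>0$. Here $H$ is the average of the principal curvatures. The genus of $M$ is the sum of the genera of its components. We write $A$ for the second fundamental form, $d_M$ for the intrinsic distance and $B(x,r)$ for intrinsic balls.

A point $p\in M$ is the center of an *$\varepsilon$-neck* if, after scaling so that $|A|(p)=1$, the ball $B(p,1/\varepsilon)$ is $\varepsilon$-close in $C^2$, in normal coordinates, to a ball centered on the waist circle of a catenoid.

**Theorem 1.1 (Curvature estimate for $H$-surfaces of bounded genus).** *Let $Q\subset N$ be compact, and let $0<a\le b$, $g\ge0$, $\delta>0$ and $0<\varepsilon\le\frac1{100}$. There is a constant $C$ with the following property. Every compact $H$-surface $M\subset N$ with $H\in[a,b]$ and genus at most $g$ contains a set $P$ of at most $C$ points, each the center of an $\varepsilon$-neck, such that for all $x\in M\cap Q$ with $d_M(x,\partial M)\geq\delta$:*

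1. $|A|(x)\le C\max\{1,\ 1/d_M(x,P)\}$;
2. $\operatorname{Area}B(x,r)\le(2+\varepsilon)\pi r^2$ *for all* $r\le 1/C$.

Delaunay surfaces with small necks show that $P$ cannot be omitted and that the constant $2$ is optimal. Rescaled helicoids show that $a$ must be positive. Indeed, embedded minimal surfaces of fixed genus can converge to singular laminations even in closed manifolds of positive scalar curvature [5].

For closed surfaces we obtain area bounds and compactness. Scalar curvature is normalized to be $-6$ in hyperbolic space.

**Theorem 1.2 (Compactness).** *Let $N$ be closed and $0<a\le b$. Let $\mathcal M$ be the class of closed connected $H$-surfaces in $N$ with $H\in[a,b]$ that separate $N$. If $\operatorname{Scal}_N>-6a^2$, include the non-separating ones as well.*

1. *Every $M\in\mathcal M$ satisfies $\operatorname{Area}(M)\le C(N,a,b)\sqrt{1+\operatorname{genus}(M)}$.*
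2. *Every sequence in $\mathcal M$ of bounded genus has a subsequence that converges to a closed, possibly disconnected, immersed surface of constant mean curvature. The convergence has multiplicity one and is smooth away from finitely many points. The only self-intersections of the limit are tangential contacts of two sheets whose mean curvature vectors point away from each other.*

Theorem 1.2 applies to all closed connected $H$-surfaces for every metric of non-negative scalar curvature, and for every metric on a rational homology sphere. For minimal surfaces in positive Ricci curvature, the area bound is due to Choi and Wang [4] and compactness to Choi and Schoen [3].

For $H>0$, the closest earlier work is that of Meeks and Tinaglia. Building on Colding and Minicozzi [6, 7], they proved the one-sided curvature estimate for $H$-disks in $\mathbb R^3$ [13] and the intrinsic curvature estimate for such disks [15]. From these they derived area bounds depending on the genus, and compactness, in flat three-tori [16]. Jiang [9] obtained area bounds in finite volume hyperbolic manifolds for $H\ge1$. In general manifolds, earlier results assume a bound on the area [22] or on the index [2, 20].

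The proof of Theorem 1.1 rests on three facts.

- By a Gauss–Bonnet argument, most of the area of a surface with many sheets and small genus lies in nearly flat disks.
- Two adjacent flat disks with opposite orientations enclose a definite volume. So if there are too many sheets, most are oriented like both of their neighbors.
- A sheet oriented like both of its neighbors cannot run into a region of large curvature.

The third fact requires the components of $M$ in an ambient ball to avoid $\partial M$, and intrinsic distance to $\partial M$ does not guarantee this. We obtain it from an inductive area bound, but only on a scale smaller by a small power. Lemma 2.6 bridges the two scales.

Section 4 contains the one-sided curvature estimate, the closure theorem and the proof of Theorem 1.2. We do not determine how many necks can converge to one point; see the conjecture on this question in [16].

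## 2. Preliminaries.

We use the following notation.

- $|U|$ is the area of $U\subset M$, and $B(U,r)$ is its intrinsic $r$-neighborhood.
- $d(x)=d_M(x,\partial M)$, which is infinite on closed components.
- $\sigma(x)=\sup\{r\le\min(1,d(x)) : |A|\le 1/r \text{ on } B(x,r)\}$. This function is $1$-Lipschitz.
- $\mathbb B(p,r)\subset\mathbb R^3$ is an open Euclidean ball, $\mathbb B(r)=\mathbb B(0,r)$, and $D_r$ is a planar disk of radius $r$.
- $M(x,r)$ is the component of $M\cap\mathbb B(x,r)$ containing $x$.

*Stable* always means stable without a volume constraint. We need two known results.

**Theorem 2.1 (Rosenberg, Souam and Toubiana [19]).** *A two-sided stable immersed surface of constant mean curvature in a complete three-manifold with $|\mathrm{sec}|\le\kappa^2$ satisfies $|A|\le C\max\{1/d,\kappa\}$, with $C$ universal. In particular, a complete such surface in $\mathbb R^3$ is a plane.*

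**Theorem 2.2 (Rosenberg [17]).** *If $\inf\operatorname{Scal}_N+6H^2>0$, then every complete connected two-sided stable immersed surface of constant mean curvature $H$ in $N$ is compact.*

Until the end of the proof of Proposition 3.6, and except in Lemma 2.5, we work in the following local setting. The ambient space is $\mathbb R^3$ with a smooth metric $h$ that dominates the Euclidean metric and is within $\varepsilon_0$ of it in $C^{10}$. The surface $M$ is a compact $H$-surface with $H\le1$. The universal constant $\varepsilon_0$ will be decreased finitely many times, and $c,C$ denote positive universal constants.

Intrinsic distances, areas and curvatures refer to $h$. Planes, graphs and the unit normal $\nu$ are Euclidean, and $\nu$ points to the side of the mean curvature vector. After a constant rescaling that makes $b\le1$, every point of $N$ has a neighborhood isometric to $\mathbb B(10)$ with such a metric. We call it a *chart*.

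The ball $B(x,\sigma(x)/10)$ is a graph over its tangent plane, with scale-invariant bounds on its derivatives. Induction on $n$ gives:

**(G)** The points that can be joined to a given point by a path of length at most $nr$ in $\{\sigma\ge r\}$ are covered by $C^n$ intrinsic balls of radius $r/100$, of total area at most $C^nr^2$.

**Lemma 2.3.** *If $r\le\min(1,d(x))$, then $|B(x,r)|\ge cr^2$. If $0<4s\le\rho\le1$ and $\phi\ge0$ is Lipschitz on $M\cap\mathbb B(p,\rho)$ and vanishes near $\partial M$, then*
$$\int_{M\cap\mathbb B(p,s)}\phi\le C\int_{M\cap\mathbb B(p,\rho)}\Big(\frac{s^2}{\rho^2}\phi+s\phi+s|\nabla\phi|\Big).\tag{2.1}$$

*Proof.* Let $\varrho$ be the $h$-distance to the center and $X=\varrho\nabla\varrho$, so that $\operatorname{div}_MX=2+O(\varrho^2)$. Integrating over $B(x,r)$ gives $(2-Cr)|B(x,r)|\le r\frac{d}{dr}|B(x,r)|$, which implies the first statement. For (2.1), insert $\phi\,(\max(\varrho,2s)^{-2}-\rho^{-2})_+X$ in the first variation formula. ∎

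The next lemma is an intrinsic form of Ilmanen's localized Gauss–Bonnet estimate [8]. Inequality (2.3) below is obtained by his argument.

**Lemma 2.4.** *Suppose that $M$ has genus at most $g$, that $0<\rho\le1$, and that $d>\rho$ on $U\subset M$. Put $\Theta=g+\rho^{-2}|B(U,\rho)|$. Then*
$$\int_U|A|^2\le C\Theta\qquad\text{and}\qquad|U\cap\{\sigma\le r\}|\le Cr^2\Theta\quad\text{for all }r>0 .$$

*Proof.* Write $E(V)=\int_V(1+|A|^2)$. We first show that if $r\le\frac1{10}$ and $d>6r$ on $V$, then
$$|V\cap\{\sigma\le r\}|\le Cr^2E(B(V,6r)).\tag{2.2}$$
If $x\in V$ and $\sigma(x)\le r$, then $|A|>1/(2r)$ somewhere in $B(x,2r)$. Maximizing $|A|\,(3r-d_M(x,\cdot))$ and using interior estimates, as in [3], gives $\int_{B(x,3r)}|A|^2\ge c$. Hence a maximal $6r$-separated subset $X$ of $V\cap\{\sigma\le r\}$ has at most $CE(B(V,6r))$ points.

Consider a geodesic leaving $X$ and minimizing the distance to $X$ up to a time $t_*\le6r$. Its polar Jacobian satisfies $j''=-Kj$, where $K$ is the Gauss curvature, so $j(t)\le t(1+\int_0^{t_*}|K|j)$. These geodesics sweep out $B(X,6r)$ without overlap. Therefore
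$$|B(X,6r)|\le18r^2\Big(2\pi\,\#X+\int_{B(X,6r)}|K|\Big),$$
and (2.2) follows from the Gauss equation.

Next let $\phi\colon M\to[0,1]$ be smooth and vanish near $\partial M$. At a regular value $\tau$, the Euler characteristic of $\{\phi\ge\tau\}$ is at least $-2g-n$, where $n$ is the number of boundary curves. By Fenchel's theorem, $n\le C\int_{\{\phi=\tau\}}(1+|A|+|k_g|)$. Also $|k_g|\le|\nabla^2\phi|/|\nabla\phi|$. The Gauss–Bonnet theorem, the Gauss equation and the coarea formula now give
$$\int\phi\,(1+|A|^2)\le Cg+C\int\big(\phi+|\nabla^2\phi|+(1+|A|)|\nabla\phi|\big).\tag{2.3}$$

Suppose that $d>l$ on $V$, where $l\le1$, and put $\sigma_l=\min(\sigma,l)$. Smooth a Lipschitz cutoff of $V$ by a partition of unity subordinate to balls $B(x_i,\sigma_l(x_i)/100)$ of bounded overlap. This gives a function $\phi$, equal to $1$ on $V$ and supported in $V'=B(V,3l/4)$, with $|\nabla\phi|\le C/l$ and $|\nabla^2\phi|\le C/(l\sigma_l)$. For $r\le l/24$, applying (2.2) at the scales $2^{-i}r$ yields
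$$\int_{V'}\frac1{\sigma_l}\le\frac{|V'|}r+CrE(B(V,l)).$$
Take $r$ to be a small multiple of $l$. Since $1+|A|\le2/\sigma_l$, inequality (2.3) becomes
$$E(V)\le Cg+Cl^{-2}|B(V,l)|+\tfrac18E(B(V,l)).$$
Iterate this from $V=B(U,\rho/2)$ with $l=\rho/4,\rho/8,\dots$. As $E(M)<\infty$, we get $E(B(U,\rho/2))\le C\Theta$. The second assertion follows from (2.2) when $r\le\rho/12$, and is trivial otherwise. ∎

The following lemma is the usual stability of limit leaves; compare [10].

**Lemma 2.5.** *Let $M_n$ be $H_n$-surfaces, with $H_n$ bounded, in a fixed complete manifold or in $\mathbb R^3$ with metrics converging to the Euclidean one. Suppose that $x_n,y_n\in M_n$ have a common limit, that their unit normals have a common limit, and that $\inf_n d_{M_n}(x_n,y_n)>0$. Suppose also that for each $R$ the balls $B(x_n,R)$ and $B(y_n,R)$ eventually have compact closure in the interior of $M_n$ and uniformly bounded $|A|$.*

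*Then, along a subsequence, there is a complete, simply connected, stable immersed surface $L$ of constant mean curvature such that $M_n$ contains normal graphs through $x_n$ converging to any given large compact domain of $L$.*

*Proof.* The curvature bounds give limits based at $x_n$ and at $y_n$, and we pass to their universal covers. Near the base point the limits do not cross, and they have the same mean curvature vector there. By the maximum principle and unique continuation they are the same surface $L$.

Over each large connected compact domain of $L$ we thus have two normal graphs in $M_n$. The set where they agree is open and closed because $M_n$ is embedded. It is not everything, because $x_n$ and $y_n$ are intrinsically apart. By the Harnack inequality, their normalized differences converge to a positive Jacobi function on $L$. ∎

We return to the local setting.

**Lemma 2.6.** *There are universal constants $J,C_0\ge2$ such that the following holds. Let $r\le\min(R,\frac14)$, $U\subset M\cap\mathbb B(p,R)$ and $U'=B(U,Jr)$. For every Lipschitz function $f\colon M\to[0,1]$,*
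$$\int_{U\cap\{\sigma\le2r\}}f\le C_0\Big(\int_{U'\cap\{\sigma\le r\}}f+r\int_{U'}|\nabla f|+\frac{R^3}r\Big).$$

*Proof.* Only points $x\in U$ with $r<\sigma(x)\le2r$ matter. Call such a point *isolated* if $\sigma\ge r/2$ on $B(x,(J-1)r)$.

If $J$ is large and $\varepsilon_0$ is small, two isolated points with $|x-y|\le r/J$ and $|\nu(x)-\nu(y)|\le1/J$ satisfy $d_M(x,y)\le r/20$. Otherwise, scale a sequence of counterexamples by $1/r$. By Lemma 2.5 and Theorem 2.1 the limit is a plane, so eventually $\sigma(x)\ge3r$, a contradiction. Consequently the isolated points have area at most $C(R/r)^3r^2$.

Among the other points choose a maximal $r/40$-separated family $\{x_i\}$. Join $x_i$ to a nearest point $y_i$ with $\sigma(y_i)=r/2$ by a geodesic $\gamma_i$. This geodesic has length at most $(J-1)r$ and lies in $\{\sigma\ge r/2\}$. The Poincaré inequality on a chain of disks along $\gamma_i$ gives
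$$\int_{B(x_i,r/40)}f\le C\int_{B(y_i,r/40)}f+Cr\int_{B(\gamma_i,r/40)}|\nabla f|.$$
By (G), the sets $B(\gamma_i,r/40)$ have bounded overlap. Summing over $i$ proves the lemma. ∎

## 3. The proof of Theorem 1.1.

A component of $M$ in a ball that is disjoint from $\partial M$ divides the ball into two parts. The normal $\nu$ points into one of them, which we call its *mean convex side*. We begin by placing a stable surface between two components that are oriented alike.

**Lemma 3.1.** *Let $\Gamma_1,\Gamma_2$ be distinct components of $M$ in a ball $\mathbb B$, both disjoint from $\partial M$. Suppose that a segment runs from $\Gamma_2$ to $\Gamma_1$, meets them only at its ends, and points transversally to the mean convex side at both ends. Then the segment meets a connected stable $H$-surface $Z$, without boundary and closed in $\mathbb B$, that either equals one of $\Gamma_1,\Gamma_2$ or is disjoint from both.*

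*Proof.* The hypothesis implies that the mean convex sides satisfy $W_1\subset W_2$. Minimize $\operatorname{Per}(G;\mathbb B)-2H\operatorname{Vol}(G)$ among sets with $W_1\subset G\subset W_2$. The obstacles are smooth, so $\partial G\cap\mathbb B$ is an almost minimal boundary and hence a $C^{1,\alpha}$ surface [23].

Away from the obstacles it is a smooth $H$-surface. The obstacles solve the same equation, so by the strong maximum principle a component that touches one of them coincides with it. Each component minimizes on at least one side and is therefore stable. Finally, $\partial G$ meets the segment. ∎

The next lemma is a case of White's constancy theorem for area blow-up sets [24]. We include a proof.

**Lemma 3.2.** *There is $\eta_0>0$ with the following property. Let $R\le\eta_0$, and let $\Gamma$ be an $H$-surface without boundary, with $H\le1$, that is closed in $D_{4R}\times\mathbb R$ and lies in $\{|x_3|\le\eta_0R\}$. If $\Gamma$ is a single graph with gradient at most $1$ over $D_R$, then the same is true over $D_{2R}$, and $|A|\le1/R$ there.*

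*Proof.* Scale so that $R=1$, and write points as $(z,x_3)$. Put
$$\psi=e^{-8|z|^2}-e^{-98}+24x_3^2.$$
For $|z|\ge\frac12$, the Euclidean Hessian of $\psi$ has trace at least $32e^{-8|z|^2}$ on every plane. So if $\eta_0$ and $\varepsilon_0$ are small, then $\Delta_\Gamma\psi\ge c$ where $|z|\ge\frac12$. Moreover $\psi_+$ has compact support on $\Gamma$, and $\psi\ge c$ over $D_3$. From $0=\int\Delta(\psi_+^2)\ge2\int\psi_+\Delta\psi$ we conclude that the area over $D_3$ is at most a constant times the area over $D_{1/2}$. It is therefore bounded.

Take a sequence of counterexamples with $\eta_0,\varepsilon_0\to0$. Over $D_3$ a subsequence converges to a stationary varifold supported in the plane. Its multiplicity is constant, and equals $1$ over $D_1$. By Allard's theorem [1] the convergence is smooth over $D_{5/2}$, a contradiction. ∎

Call a point *$r$-flat* if $\sigma\ge kr$ there. Since $M$ does not cross itself, we can fix $k\ge100$ so large that the following holds. If $x,y$ are $r$-flat and $|x-y|\le20r$, then a neighborhood of $y$ in $M$ is a graph with gradient at most $\frac1{100}$ over the disk $D_{20r}\subset T_xM$ centered at $x$. We call this graph the *sheet* of $y$.

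**Definition 3.3.** Let $S\subset M$, and let $\eta$ be the small constant fixed in Lemma 3.4. A point $x\in S$ is *$r$-sandwiched in $S$* if there are points $x^\pm=x\pm t^\pm\nu(x)$, with $0<t^\pm\le\eta r$, such that:

- $x,x^+,x^-$ are $r$-flat points of $M$ whose sheets over $D_r\subset T_xM$ lie in $S$;
- the two open regions between these three sheets contain no point of $S$.

It is *aligned* if, in addition, $\nu(x^\pm)\cdot\nu(x)>0$.

The points $x^\pm$ are the first points of $S$ on the two normal half-lines, so they do not depend on $r$. If $x$ and $y\in B(x,r/2)$ are both $r$-sandwiched, the normal line at $y$ first meets $S$ on the sheets of $x^\pm$. Thus
$$y^\pm\in B(x^\pm,2r),\quad\text{and }y\text{ is aligned if and only if }x\text{ is.}\tag{3.1}$$

The next lemma plays the role of the estimate for three nearby $H$-disks in [14, Corollary 4.6]. It makes no topological assumption.

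**Lemma 3.4.** *There are $\eta,c_1\in(0,\frac1{100})$ with the following property. Let $s\le1$ and $r\le c_1s$. Suppose that $x$ is $r$-sandwiched in $S$ and aligned, and that $M(x,s)$ and $M(x^\pm,s)$ lie in $S\setminus\partial M$. Then $\sigma(x)\ge c_1s$.*

*Proof.* Let $\Gamma,\Gamma^\pm$ be the components of $M\cap\mathbb B(x,s/2)$ through $x,x^\pm$. They lie in $S$. The segment $[x^-,x^+]$ meets $S$ only at the three points, and crosses it each time towards the mean convex side. Consecutive crossings of a single component have opposite signs, so $\Gamma\ne\Gamma^\pm$. Lemma 3.1 gives stable surfaces $Z^\pm$ meeting the segments $[x,x^\pm]$.

If one of them is $\Gamma$, Theorem 2.1 finishes the proof. Assume then that both are disjoint from $\Gamma$. They lie on opposite sides of it.

Near its segment, $Z^\pm$ has $|A|\le C/s$ and passes within $\eta r$ of $x$ without crossing the sheet of $x$. Comparing the two surfaces at distance $\sqrt\eta\,r$ shows that their tangent planes make an angle of at most $C\sqrt\eta$. Hence $Z^\pm$ contains the graph of a function $u^\pm$ over $D_{cs}\subset T_xM$, with $u^-<u^+$ and
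$$|u^\pm(z)|\le\eta r+C\sqrt\eta\,|z|+C|z|^2/s.$$

Let $\Gamma'$ be the part of $\Gamma$ between these graphs. Since $Z^\pm$ does not cross $\Gamma^\pm$, the only part of $\Gamma'$ over $D_r$ is the sheet of $x$. If $\eta$ and $c_1$ are small, then for every $R\in[r,2c_1s]$ the part of $\Gamma'$ over $D_{4R}$ lies in $\{|x_3|\le\eta_0R\}$. Apply Lemma 3.2 with $R=r,2r,4r,\dots$ until $R\in[c_1s,2c_1s]$. This gives $\sigma(x)\ge c_1s$. ∎

We now count the points that are not sandwiched or not aligned. This is where $H>0$ is essential.

**Lemma 3.5.** *Let $\Sigma$ be a union of components of $M\cap\mathbb B(2R)$. Let $r\le\min(1,R/100)$ and $t\ge r$, and let $I\subset\mathbb R$ be a closed set containing $t$. Put $S=\Sigma\cap\{d\ge t\}$. Let $Y$ be the set of points of $\Sigma\cap\mathbb B(R+10r)\cap\{d\ge t-r\}$ at which $\sigma\le3kr$ or $\operatorname{dist}(d,I)\le2kr$.*

1. *Outside a set of area at most $C(|Y|+R^3/r)$, every $x\in S\cap\mathbb B(R)$ is $r$-sandwiched in $S$, and $d(x),d(x^\pm)\notin I$.*
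2. *Outside a further set of area at most $CR^3/(Hr^2)$, these points are aligned.*

*Proof.* Call $y\in S$ *regular* if $\sigma(y)\ge2kr$ and $\operatorname{dist}(d(y),I)\ge kr$. If $y\in S\cap\mathbb B(R+5r)$ is not regular, then $B(y,r)\subset Y$.

Cover $\mathbb B(R)$ by balls of radius $\eta r/4$ whose centers lie in $\mathbb B(R)$ and are $\eta r/4$-separated. There are at most $C(R/r)^3$ of them. Let $\mathbb B'$ be one that contains a regular point $y_0$, and regard $T_{y_0}M$ as horizontal.

Consider all sheets over $D_{10r}$ that meet $\mathbb B'$ and contain a regular point of $\mathbb B(y_0,5r)$. They are ordered graphs $u_1<\dots<u_n$. They lie in $S$ and consist of $r$-flat points with $d\notin I$.

Call the gap between $u_j$ and $u_{j+1}$ *occupied* if it contains a point $y\in S$ over $D_{2r}$. Such a point is not regular. Otherwise its sheet would run between $u_j$ and $u_{j+1}$, so it would meet $\mathbb B'$ and belong to our list. Thus $B(y,r)$ is a subset of $Y$, of area at least $cr^2$, contained in this gap. The number of occupied gaps is therefore at most $Cr^{-2}|Y\cap\mathbb B(y_0,5r)|$.

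A point of $\mathbb B'$ on $u_j$ has the properties in item 1 unless $j\in\{1,n\}$ or an adjacent gap is occupied. Each sheet meets $\mathbb B'$ in area at most $Cr^2$. Summing over the balls proves item 1.

Suppose that $u_j$ and $u_{j+1}$ have opposite orientations. Subtracting their equations gives $\mathcal Lw=\pm4H$ for $w=u_{j+1}-u_j>0$. By interior estimates, the coefficients of the linear operator $\mathcal L$ and their first two derivatives obey scale-invariant bounds. A standard bump function $\chi$ on $D_r$ therefore has $|\mathcal L^*\chi|\le Cr^{-2}$, and testing the equation with $\chi$ gives
$$\int_{D_r}w\ge cHr^4 .$$
All the gaps over $D_r$ together have volume at most $Cr^3$. So there are at most $C/(Hr)$ such pairs for each ball $\mathbb B'$, which proves item 2. ∎

The central step is an area bound for the curved part of $M$. Define
$$F(t,\rho)=\sup_{p\in\mathbb R^3}\big|\{x\in M\cap\mathbb B(p,\rho) : d(x)\ge t,\ \sigma(x)\le\rho\}\big|.$$
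Lemma 2.6 with $f=1$ gives, for $\rho\le\frac14$,
$$F(t+J\rho,2\rho)\le C\big(F(t,\rho)+\rho^2\big).\tag{3.2}$$

**Proposition 3.6.** *There is a universal $\beta>0$ such that, given $a\in(0,1]$ and $g$, there are $\Lambda$ and $\rho_0$ with the following property. If $H\in[a,1]$ and $M$ has genus at most $g$, then $F(2\rho^\beta,\rho)\le\Lambda\rho$ for all $\rho\le\rho_0$.*

*Proof.* Let $m=\log_2C_0\ge1$, $\beta=1/(24m)$ and $\Lambda=\theta^{-4}/a$, where $\theta\le\frac1{100}$ is a universal constant chosen at the end. The constants $C$ below do not depend on $\theta$, $a$ or $g$. We take $\rho_0$ small in terms of all three.

Fix $\tau>0$ and put $t(\rho)=\tau+\rho^\beta$. We prove that $F(t(\rho),\rho)\le\Lambda\rho$ for all $\rho\le\rho_0$. Since $\tau$ is arbitrary, this implies the proposition. The inequality holds for very small $\rho$, because $\sigma$ has a positive minimum on $\{d\ge\tau\}$. As in the chord-arc argument of [7], we therefore consider a first scale at which it fails.

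Suppose that the inequality holds at $\rho/2$ and fails at $\rho$. After a translation, the set
$$T=\{x\in M\cap\mathbb B(\rho): d(x)\ge t(\rho),\ \sigma(x)\le\rho\}$$
has area greater than $\mathcal A:=\Lambda\rho$. We use the lengths
$$r=\rho^{5/4},\quad s=\rho^{1+3\beta},\quad\ell=\theta\rho,\quad R=(J+2)\rho,\quad\omega=\rho^{2\beta},\quad\lambda=\tfrac14\big(t(\rho)-t(\rho/2)\big).$$
Here $\lambda=c\rho^\beta$ and $r\ll s\ll\ell<R\ll\omega\ll\lambda$. Put $t_0=t(\rho)-3\lambda=t(\rho/2)+\lambda$.

Let $\Sigma$ be the union of those components of $M\cap\mathbb B(2R)$ that contain a point with $\sigma\le\rho$. Then $\sigma\le100R$ on $\Sigma$. Indeed, a component containing a point $x$ with $\sigma(x)>100R$ lies in $B(x,10R)$, where $\sigma>90R$. The bound at $\rho/2$ and a bounded number of applications of (3.2) now give
$$|\Sigma\cap\{d\ge t_0\}|\le C\mathcal A.\tag{3.3}$$
We may assume that $g\le1/\rho\le\mathcal A/\rho^2$. Then Lemma 2.4 gives
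$$\big|\Sigma\cap\mathbb B(R+\rho)\cap\{d\ge t_0+\lambda/2\}\cap\{\sigma\le u\}\big|\le C\mathcal A\,u^2/\rho^2\quad\text{for all }u>0.\tag{3.4}$$
By (3.3) and averaging, we can choose $t\in[t_0+\lambda,t_0+2\lambda]$ so that
$$|\Sigma\cap\{t-\omega\le d\le t+2\omega\}|\le C\mathcal A\,\omega/\lambda,\tag{3.5}$$
$$|\Sigma\cap\{|d-t|\le3kr\ \text{ or }\ |d-t-\omega|\le3kr\}|\le C\mathcal A\,r/\lambda.\tag{3.6}$$

Put $S=\Sigma\cap\{d\ge t\}$, and note that $B(T,J\rho)\subset S\cap\mathbb B(R)$. Let $\mathcal N$ be the set of points $x\in S\cap\mathbb B(R)$ that are $r$-sandwiched in $S$ and aligned, and satisfy $d(x),d(x^\pm)\ge t+\omega$. We show that $\mathcal N$ contains most of $T$, and also that it contains very little of $T$.

**Claim 3.7.** $|T\setminus\mathcal N|\le C\mathcal A(\theta^2+\rho^\beta)$.

*Proof.* Apply Lemma 3.5 at scale $\ell$ with $I=[t,t+\omega]$. By (3.4) and (3.5), $|Y|\le C\mathcal A(\theta^2+\rho^\beta)$. Also
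$$R^3/\ell\le R^3/(H\ell^2)\le C\rho/(a\theta^2)=C\theta^2\mathcal A.$$
So, outside a set of area $C\mathcal A(\theta^2+\rho^\beta)$, the points of $T$ are $\ell$-sandwiched and aligned, with $d(x),d(x^\pm)>t+\omega$.

Apply item 1 of Lemma 3.5 again, at scale $r$, with $I=\{t\}\cup[t+\omega-2r,t+\omega]$. By (3.4) and (3.6), its exceptional set $X$ satisfies
$$|X|\le C\big(\mathcal Ar^2/\rho^2+\mathcal Ar/\lambda+\rho^3/r\big)\le C\mathcal A\rho^{1/2}.\tag{3.7}$$
Since $x^\pm$ do not depend on the scale, a point of $T$ outside both exceptional sets lies in $\mathcal N$. ∎

**Claim 3.8.** $\sigma\ge c_1s$ on $\mathcal N$.

*Proof.* By Lemma 3.4, it suffices to show that $M(y,s)\subset S$ whenever $y\in\Sigma\cap\mathbb B(R+\rho)$ and $d(y)\ge t+\omega$. Apply (2.1) to the function that equals $\min\{1,2(d-t_0)_+/\lambda\}$ on $\Sigma$ and vanishes elsewhere. By (3.3), and since $\rho^2\le s\lambda$,
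$$\big|\Sigma\cap\{d\ge t_0+\lambda/2\}\cap\mathbb B(y,2s)\big|\le C\mathcal A\Big(\frac{s^2}{\rho^2}+\frac s\lambda\Big)\le\frac{C\Lambda s^2}\rho .$$

If $M(y,s)\not\subset S$, then $d$ takes every value in $[t,t+\omega]$ on $M(y,s)$. The set on the left then contains at least $\omega/(2s)$ disjoint intrinsic balls of radius $s$. By Lemma 2.3, $\omega\le C\Lambda s/\rho$. This says that $\rho^{2\beta}\le C\Lambda\rho^{3\beta}$, which is false for small $\rho$. ∎

**Claim 3.9.** $|T\cap\mathcal N|\le C\mathcal A\rho^{1/8}$.

*Proof.* Let $f=(1-2d_M(\cdot,\mathcal N)/r)_+$. By Claim 3.8, $f$ vanishes on $\{\sigma\le c_1s/2\}$.

Suppose that $y\in S\cap\mathbb B(R)$ has $f(y)>0$ and $y\notin X$. Then $y$ is $r$-sandwiched and lies within intrinsic distance $r/2$ of a point of $\mathcal N$. By (3.1), $y$ is aligned and $d(y),d(y^\pm)\ge t+\omega-2r$. These three values avoid $[t+\omega-2r,t+\omega]$, so $y\in\mathcal N$.

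Thus $\nabla f=0$ almost everywhere on $S\cap\mathbb B(R)\setminus X$, and (3.7) gives
$$\rho\int_{B(T,J\rho)}|\nabla f|\le\frac{2\rho}r|X|\le C\mathcal A\rho^{1/4}.$$
Apply Lemma 2.6 at the scales $\rho/2,\rho/4,\dots$, starting from $U=T$, until the scale is less than $c_1s/2$. All the neighborhoods that occur lie in $B(T,J\rho)$. The number of steps is at most $\log_2(\rho/s)+C$, and the last integral of $f$ vanishes. Hence
$$|T\cap\mathcal N|\le\int_Tf\le C\Big(\frac\rho s\Big)^m\Big(\mathcal A\rho^{1/4}+\frac{\rho^3}s\Big).$$
Since $(\rho/s)^m=\rho^{-1/8}$ and $\rho^3/s\le\mathcal A\rho^{1/4}$, the claim follows. ∎

Claims 3.7 and 3.9 give $\mathcal A<|T|\le C\mathcal A(\theta^2+\rho^\beta+\rho^{1/8})$. This is false if we choose first $\theta$ and then $\rho_0$ small. The proposition is proved. ∎

We now return to a general manifold $N$. Constants may depend on $N,Q,a,b,g,\delta,\varepsilon$, and the balls $\mathbb B$ are taken in charts.

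**Corollary 3.10.** *There are $\rho_1\in(0,\delta)$ and $C$ such that, for every $M$ as in Theorem 1.1, the set $U=\{x\in M\cap Q: d(x)\ge\delta,\ \sigma(x)\le\rho_1\}$ satisfies $\int_U(1+|A|^2)\le C$.*

*Proof.* Cover a compact neighborhood of $Q$ by the unit balls of finitely many charts. In each chart, replace $M$ by a compact subsurface of $M\cap\mathbb B(10)$ containing $M\cap\mathbb B(9)$. If $\rho_1$ is small, Proposition 3.6 bounds the area of $B(U,\rho_1)$. Lemma 2.4 then bounds the total curvature of $U$. ∎

**Proposition 3.11.** *Let $M_n$ be surfaces as in Theorem 1.1, and let $x_n\in M_n$ satisfy $x_n\to p$, $d(x_n)\ge\delta$ and $\sigma(x_n)\to0$. After passing to a subsequence, the following holds for every small $s$.*

*The component $\Gamma_n$ of $M_n\cap\mathbb B(p,s)$ containing $x_n$ eventually avoids $\partial M_n$ and has bounded total curvature. It converges with multiplicity one, smoothly away from $p$, to two graphs of constant mean curvature. These are tangent at $p$, and their mean curvature vectors point away from each other.*

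*Proof.* Apply Corollary 3.10 to a compact neighborhood of $p$, with $\delta/2$ in place of $\delta$. The balls $B(x_n,\rho_1/2)$ then have bounded area and total curvature.

Use (2.1) twice, with cutoffs depending on $d_{M_n}(x_n,\cdot)$. The radii $(\sqrt s,1)$ give $|B(x_n,3\rho_1/8)\cap\mathbb B(p,\sqrt s)|\le C\sqrt s$. The radii $(2s,\sqrt s)$ then give
$$|B(x_n,\rho_1/3)\cap\mathbb B(p,2s)|\le Cs^{3/2}.$$
A path in $\Gamma_n$ from $x_n$ to $\partial B(x_n,\rho_1/4)$ would make this area at least $c\rho_1s$. So $\Gamma_n\subset B(x_n,\rho_1/4)$ for small $s$.

The compactness argument of Choi and Schoen [3] now applies; see [2, 22] for $H>0$. A subsequence converges smoothly away from finitely many points, and we shrink $s$ so that $p$ is the only one. The limit has finite total curvature, so $|A|=o(1/|x-p|)$ on it. Each of its finitely many ends at $p$ is therefore an annulus whose blow-ups are planes. These planes have multiplicity one because $\Gamma_n$ is embedded. By Allard's theorem each end extends smoothly across $p$, and the extended ends are mutually tangent because they do not cross.

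Thus, for small $s$ and large $n$, the part of $\Gamma_n$ over an annulus around $p$ consists of ordered graphs, each converging to a smooth graph through $p$. As $\Gamma_n$ separates the ball, their orientations alternate.

Two consecutive graphs cannot have mean curvature vectors pointing towards each other, since their limits would violate the maximum principle at $p$. So there are at most two graphs, and if there are two, they are oriented as stated. If there were only one, Allard's theorem would contradict $\sigma(x_n)\to0$. ∎

*Proof of Theorem 1.1.* Suppose that item 2 fails at points $x_n\in M_n$ with radii $r_n\to0$. Then $\sigma(x_n)\to0$. By Proposition 3.11 and the monotonicity formula, the area ratios of $B(x_n,r_n)$ have upper limit at most $2$, a contradiction.

For item 1, fix a compact neighborhood $Q'$ of $Q$ and a large constant $C_1$. Consider centers $p\in Q'$ of $\varepsilon$-necks with $d(p)\ge\delta/2$ and $|A|(p)\ge C_1$. Let $P$ be a maximal set of such centers for which the balls $B(p,1/|A|(p))$ are disjoint. Each of these balls has total curvature at least $c$. Corollary 3.10, applied with a larger compact set and with $\delta/4$, therefore bounds the size of $P$.

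Suppose that item 1 fails, so that $|A|(x_n)\min\{1,d_{M_n}(x_n,P_n)\}\to\infty$ along a sequence. Choose $r_n\to0$ with $r_n\le\frac12d_{M_n}(x_n,P_n)$ and $r_n|A|(x_n)\to\infty$. Let $y_n$ maximize $|A|\,(r_n-d_{M_n}(x_n,\cdot))$. Then
$$|A|(y_n)\,d_{M_n}(y_n,P_n)\to\infty.\tag{3.8}$$

After scaling by $|A|(y_n)$, a subsequence converges near $y_n$ to a complete minimal surface in $\mathbb R^3$ with $\max|A|=|A|(0)=1$. By Proposition 3.11 and monotonicity, the limit has finite total curvature and area ratios at most $2$, counted with multiplicity. It is embedded, by the maximum principle, and it is not flat. So it has two ends and multiplicity one, and by Schoen's theorem [21] it is a catenoid. Hence $y_n$ is the center of an $\varepsilon$-neck for large $n$.

By maximality, $B(y_n,1/|A|(y_n))$ meets $B(p,1/|A|(p))$ for some $p\in P_n$. If $|A|(p)\ge|A|(y_n)$, then $d_{M_n}(y_n,p)\le2/|A|(y_n)$. Otherwise $y_n$ lies in the neck centered at $p$, so $|A|(y_n)\le2|A|(p)$ and $d_{M_n}(y_n,p)\le4/|A|(y_n)$. Both cases contradict (3.8). ∎

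## 4. Consequences of the curvature estimate.

The one-sided curvature estimates of [6, 13] require the surface to be a disk, because a small catenoid can lie close to a plane. When $H$ is bounded away from zero, a genus bound is enough, in any ambient manifold. In contrast with [13], the constants depend on $a$.

**Theorem 4.1 (One-sided curvature estimate for $H$-surfaces).** *Let $\Pi\subset N$ be a smooth two-dimensional submanifold without boundary whose mean curvature has absolute value less than $a$, and let $Q\subset\Pi$ be compact. Given $b,g,\delta$, there is $C$ with the following property. If $M$ is a compact $H$-surface disjoint from $\Pi$, with $H\in[a,b]$ and genus at most $g$, then $|A|(x)\le C$ whenever $d(x)\ge\delta$ and $\operatorname{dist}_N(x,Q)\le1/C$.*

*Proof.* Otherwise Proposition 3.11 applies at a point $p\in Q$. The connected surfaces $\Gamma_n$ lie on one side of $\Pi$, and so do both limit graphs. One of these graphs touches $\Pi$ at $p$ with its mean curvature vector, of length at least $a$, pointing towards $\Pi$. This contradicts the comparison principle. ∎

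Meeks and Rosenberg [11] proved that the closure of a complete embedded minimal surface of positive injectivity radius is a lamination. For $H>0$, the lamination structure and properness were known under the assumption of a curvature bound [12, 18]. We can now supply that bound. Say that $M$ has *locally finite genus* if every point of $N$ has a neighborhood $U$ such that $M\cap U$ has finite genus.

**Theorem 4.2 (Closure theorem).** *Let $N$ be complete, and let $M\subset N$ be a complete connected $H$-surface without boundary. Suppose that $M$ has locally finite genus or positive injectivity radius.*

1. *$|A|$ is bounded on $M\cap Q$ for every compact $Q\subset N$. Hence the closure of $M$ is a weak $H$-lamination in the sense of [12].*
2. *If $M$ is not proper, its closure contains a complete non-compact stable immersed surface of constant mean curvature $H$.*
3. *If $\inf\operatorname{Scal}_N+6H^2>0$, then $M$ is proper.*

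*Proof.* Suppose that $x_n\to p$ in $N$ and $|A|(x_n)\to\infty$. The sequence diverges in $M$.

Assume first that $M\cap U$ has finite genus for some neighborhood $U$ of $p$. For small $\delta$, after passing to a subsequence, the closed balls $\overline B(x_n,\delta)$ are disjoint and lie in $U$. Apply Corollary 3.10 to compact subsurfaces of $M\cap U$ containing more and more of these balls. The area of the curved part stays bounded, while each $x_n$ with $n$ large contributes at least $c\rho_1^2$ to it. This is a contradiction.

If the injectivity radius exceeds $\delta$, apply Theorem 1.1 to the disks $\overline B(x_n,\delta)$. It produces necks whose curvature tends to infinity. These contain closed geodesics whose lengths tend to zero, again a contradiction. This proves item 1.

If $M$ is not proper, some sequence $x_n$ diverges in $M$ and converges in $N$ together with its normals. We may assume that $d_M(x_n,x_{n+1})\ge1$. Lemma 2.5, with $y_n=x_{n+1}$, gives a complete stable limit $L$. If $L$ were compact, a normal graph over it would be open and closed in $M$, and $M$ would be compact. This proves item 2. Item 3 follows from Theorem 2.2. ∎

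Item 3 applies for every $H>0$ in non-negative scalar curvature, and for $H>1$ in hyperbolic manifolds. The special case $N=\mathbb R^3$ is the properness assertion, for $H>0$, of the finite genus conjecture in [15].

*Proof of Theorem 1.2.* Rescale $N$ so that $b\le1$ and $N$ is covered by the unit balls of finitely many charts. Let $M\in\mathcal M$ have genus $g$, and put $\alpha(r)=|\{\sigma\le r\}|$. Constants now depend only on $N,a,b$.

In each chart, cut $M$ off outside $\mathbb B(9)$ and apply Lemma 3.5 with $R=2$, $\Sigma=M\cap\mathbb B(4)$, $t=1$ and $I=\{1\}$. For small $r$, it shows that all points of $M$, except for a set of area at most $C(\alpha(3kr)+r^{-2})$, are $r$-sandwiched and aligned in some chart.

If $M$ separates $N$, no point is aligned. Lemma 2.4 then gives
$$|M|\le Cr^2(g+|M|)+Cr^{-2}.$$
Taking $r^2=c/\sqrt{1+g}$ proves item 1 in this case.

In general, put $\rho=c_1/2$. By Lemma 3.4 with $s=1$, the aligned points found above have $\sigma>\rho$. Lemmas 2.4 and 2.6 give
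$$\alpha(\rho)\le Cr^2\big(g+\alpha(2\rho)\big)+Cr^{-2},\qquad\alpha(2\rho)\le C\big(\alpha(\rho)+1\big).$$
The same choice of $r$ yields $\alpha(2\rho)\le C\sqrt{1+g}$.

Now suppose that $\operatorname{Scal}_N>-6a^2$. We claim that there is $n=n(N,a,b)$ such that the points at intrinsic distance more than $n$ from $\{\sigma\le\rho\}$ have area at most $n$. If not, take a sequence of counterexamples $M_n$. Compactness of the unit tangent bundle of $N$ provides pairs of such points that satisfy the hypotheses of Lemma 2.5. The limit $L$ is compact by Theorem 2.2. Since $M_n$ is connected, it is the image of a small normal graph over $L$. Its area is then bounded, a contradiction.

By Lemma 2.3, the set $\{\sigma=\rho\}$ is covered by $C\alpha(2\rho)$ balls of radius $\rho/2$ centered on it. By (G), the points within distance $n$ of $\{\sigma\le\rho\}$ have area at most $C\alpha(2\rho)$. This completes the proof of item 1.

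For item 2, the areas are bounded by item 1 and the total curvatures by Lemma 2.4. As in Proposition 3.11, a subsequence converges away from a finite set, with finite multiplicities, to a closed immersed surface. The branches through a point do not cross. By the maximum principle there is at most one branch with each orientation, and two branches curve away from each other.

Suppose that a component $L$ has multiplicity at least two. Over $L$ minus small disks about the singular points, consider the sheet of $M_n$ farthest in the direction of $\nu$. Let $p\in L$ be a singular point, and choose coordinates in which $\nu$ points upwards there. Over a small annulus around $p$ our sheet is the top graph of $M_n$, and the next graph has the same orientation. So these graphs lie in distinct components $\Gamma_1,\Gamma_2$ of $M_n\cap\mathbb B(p,s)$.

Apply Lemma 3.1 to a vertical segment between them at distance $s'\ll s$ from $p$. By Theorem 2.1, the resulting surface $Z$ contains a nearly horizontal graph that cuts across $\mathbb B(p,2s')$ and meets this segment. Suppose that the curvature of $\Gamma_1$ were unbounded near $p$. Then $Z\ne\Gamma_1$, so the two are disjoint. But by Proposition 3.11, the top graph would be joined inside $\mathbb B(p,2s')$ to a lower graph of $\Gamma_1$, which lies on the other side of $Z$. This is impossible.

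Hence the top sheet extends across every singular point to a normal graph over all of $L$. Since $M_n$ is connected, it is the image of this graph, so $|M_n|\le|L|+o(1)$. This contradicts the assumed multiplicity and finishes the proof. ∎
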